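\documentclass[11pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\Zp{\mathbb{Z}_p}
\def\Qp{\mathbb{Q}_p}
\def\Cp{\mathbb{C}_p}
\def\W{\mathcal{W}}
\def\K{\mathcal{K}}
\def\J{\mathcal{J}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\Iw{\mathrm{Iw}}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The Radius of Properness of the Eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Diao and Liu proved that the eigencurve satisfies the valuative criterion for properness. We prove an optimal quantitative form of their theorem, for every prime $p$ and tame level $N$: the connected family through an eigenform of slope $h$ is finite over a disc of weights of radius $c/(h+1)$. No bound on the radius is needed if the disc contains no integral weight. If it contains one, the order of magnitude $1/h$ cannot be improved.
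\end{abstract}

\section{Introduction}

Fix a prime $p$ and a tame level $N$ prime to $p$, and let $\pi:\mathcal{C}_{p,N}\to\W_N$ be the weight map of the eigencurve \cite{CM98,Buz07}. Coleman and Mazur asked whether a family of finite slope eigenforms over a punctured disc can have a limit of infinite slope. Diao and Liu \cite{DL16} proved that it cannot: $\pi$ satisfies the valuative criterion for properness. Since $\pi$ has infinite degree, this criterion does not tell us whether a given connected family is proper in the usual sense. In this paper we answer the following question.
\begin{quote}
Given an overconvergent eigenform of slope $h$, over how large a disc of weights must the connected family through it be proper, that is, finite?
\end{quote}

Special cases of the valuative criterion were first proved by Buzzard and Calegari \cite{BC06,Cal08}, and Ye \cite{Ye} gave a second proof of the general case. Variants have been obtained for the extended eigencurve \cite{Bel} and for Hilbert eigenvarieties \cite{Hat,Zhu}. Hattori and Newton \cite{HN} deduced from the criterion that irreducible components of finite degree are finite. These results give no radius. Wan's work on the Gouv\^ea--Mazur conjecture \cite{Wan98} leads to radii of the form $p^{-O(h^2)}$, and the conjecture itself concerns the radius $p^{-h}$. Much more is known in two situations. Near the boundary of weight space the eigencurve is a disjoint union of finite pieces \cite{BK05,LWX17,RZ22,DY}. For $p\geq11$ and residual representations that are reducible and very generic at $p$, Liu, Truong, Xiao and Zhao \cite{LTXZ} determined all slopes by proving the ghost conjecture of Bergdall and Pollack \cite{BP19}; see \cite{BP26,Wang} for extensions.

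Let $\W$ be a connected component of $\W_N$ consisting of even characters. It is an open unit disc. We call a weight \emph{integral} if its restriction to $\Zp^\times$ is $x\mapsto x^k$ for some $k\in\ZZ$. The \emph{slope} of an eigenform is the valuation of its $U_p$-eigenvalue. Our main result has no hypothesis on $p$, on $N$ or on the residual representation.

\begin{theorem}\label{main}
There are constants $c,C>0$, depending only on $p$ and $N$, such that the following holds for every closed disc $B\subset\W$ of radius $\rho$.
\begin{enumerate}
\item[(1)] If a point of $\pi^{-1}(B)$ has slope $h$ and $\rho\leq c/(h+1)$, then the connected component of $\pi^{-1}(B)$ containing it is finite over $B$.
\item[(2)] If $B$ contains no integral weight, then every connected component of $\pi^{-1}(B)$ is finite over $B$.
\item[(3)] If $B$ contains an integral weight, then $\pi^{-1}(B)$ has an irreducible component of infinite degree over $B$ which contains a point of slope at most $C/\rho$.
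\end{enumerate}
\end{theorem}

We do not claim that the slope is constant on the families in (1); for obstructions to this, see \cite{Ber}. Near a puncture, the slope at distance $\rho$ would be $O(\log(1/\rho))$, whereas (1) excludes every slope below $c/\rho-1$. So (1) contains the theorem of Diao and Liu.

\begin{cor}[\cite{DL16}]\label{cor:DL}
Every morphism from the punctured closed unit disc to $\mathcal{C}_{p,N}$ extends over the puncture.
\end{cor}

Part (2) is a special case of the next theorem. It extends the decomposition known near the boundary to all weights outside the closure of the integral ones. By (3), it cannot be extended to any disc around an integral weight.

\begin{theorem}\label{thm:decomp}
Let $V$ be the complement in $\W$ of finitely many closed discs which together contain all integral weights. Then $\pi^{-1}(V)$ is a disjoint union of countably many spaces finite over $V$.
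\end{theorem}

We now outline the proof, which uses no Galois representations. In \S2 we construct a Fredholm series $F$, divisible by that of $U_p$, from an operator on a free module. The idea of enlarging the cohomology to a free module appears in \cite{DY}, with a different construction.

In \S3 we compute the Gauss norm of $F$ exactly, along a sequence of radii, at every weight outside the closure of the integral ones. The use of Mahler bases and the equality at a wildly ramified classical weight come from \cite{LWX17}. Regular behaviour at all these weights was predicted in \cite{BP19}.

In \S4 we divide the coefficients of $F$ by polynomials modelled on the ghost series, and expand the quotients into rapidly decreasing terms with known poles. The vanishing of minors used there is a version of the corank estimate of \cite{LTXZ}.

The main difficulty, treated in \S5, is to bound these quotients from below at a prescribed weight. At an integral weight, one pole obstructs the maximum principle. We remove it by restricting $F$ to a rational curve through the two points where the $p$-new forms make $F$ vanish. The theorems are deduced in \S6.

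\subsection*{Notations}
We work over $\Cp$, with $v(p)=1$. Points $y$ are points of Berkovich spaces, and $v_y$ is the valuation at $y$. Put $(q,q')=(p,p-1)$ for odd $p$, and $(q,q')=(4,2)$ for $p=2$.

The component $\W$ determines a character $\chi$ modulo $N$. We label its points by characters $\kappa$ of $\Zp^\times$, so that forms of weight $k+2$ have $\kappa(x)=x^k$. The coordinate on $\W$ is $w=\kappa(\exp q)-1$, and $w_j=\exp(qj)-1$. The set $\K=\{k\in\ZZ:x^k\in\W\}$ is a residue class modulo $q'$; let $\overline{\K}$ be its closure in $\Zp$. Near $\overline\K$ we also use the coordinate $s$ given by $w=\exp(qs)-1$. For $a\in\overline\K$ and $x\geq2$, let $B(a,x)$ be the disc $v(s-a)\geq x$ and let $\eta(a,x)$ be its Gauss point. Unless stated otherwise, constants depend only on $p$ and $N$.

\section{A Fredholm series for the eigencurve}

\subsection{Slopes}
For an entire series $P=\sum a_iZ^i$ with $a_0=1$ over an open subset of $\W$, put
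\[
L_P(y,h)=\max_i\,(ih-v_y(a_i)).
\]
This is convex in $h$, and its right derivative $L'_P(y,h)$ is the number of Newton slopes $\leq h$ of $P$ at $y$. We have $L_{PQ}=L_P+L_Q$. On a closed disc, $L_P(\cdot,h)$ is largest at the Gauss point.

\begin{lemma}\label{lem:sep}
Let $V\subset\W$ be an affinoid open and $\varpi\in\mathcal{O}(V)^\times$. If $L_P'(y,v_y(\varpi))$ is independent of $y\in V$, then the part of the zero locus of $P$ where the slope is at most $v(\varpi)$ is open and closed, and finite over $V$.
\end{lemma}
\begin{proof}
Rescale so that $\varpi=1$, and let $m$ be the common value. Then $a_m$ is a unit, and the supremum norm of $a_i/a_m$ is $\leq1$ for all $i$ and $<1$ for $i>m$. Apply Weierstrass preparation on discs of radius $1$ and slightly larger than $1$.
\end{proof}

Let $F_\chi$ be the characteristic series of $U_p$ on overconvergent forms over $\W$. We use the following standard facts \cite{Col96,Col97,CM98,Buz07,Con99}.
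\begin{itemize}
\item The eigencurve over $\W$ is finite and surjective over the zero locus of $F_\chi$, and all slopes are nonnegative.
\item For $0<k\in\K$, the space $M_{k+2}(\Gamma_0(Np),\chi)$ has slopes $\leq k+1$, and accounts for all eigenvalues of slope $<k+1$ with their multiplicities.
\item Over a disc, a Fredholm series is a product of irreducible ones, which correspond to the irreducible components of its zero locus. Each component is covered by affinoids that are finite flat over affinoid opens of the base.
\end{itemize}

\subsection{Mahler coefficients}
Let $\Iw\subset\GL_2(\Zp)$ be the group of matrices that are upper triangular modulo $p$. A matrix $\gamma=\mat{\gamma_1}{\gamma_2}{\gamma_3}{\gamma_4}\in M_2(\Zp)$ with $p\mid\gamma_3$ and $\gamma_4\in\Zp^\times$ acts on continuous functions $f:\Zp\to\Zp[[w]]$ by
\[
(f|\gamma)(x)=\kappa(\gamma_3x+\gamma_4)\,f\Big(\frac{\gamma_1x+\gamma_2}{\gamma_3x+\gamma_4}\Big),
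\]
where $\kappa$ is the universal character. For $0\leq k\in\K$, the same formula with $\kappa=x^k$ defines an action of $\GL_2(\Qp)$ on the space $V_k$ of polynomials of degree $\leq k$.

Put $\J=\ZZ$ for odd $p$ and $\J=\K$ for $p=2$. Define $\omega_m$ for $m\in\ZZ$ by $\omega_0=1$ and
\[
\omega_{m+1}/\omega_m=w-w_m\quad(m\in\J),\qquad \omega_{m+1}=\omega_m\quad(m\notin\J).
\]

\begin{lemma}\label{lem:mahler}
For $\gamma\in\Iw$ and $m'\geq m\geq0$, the coefficient of $\binom{x}{m'}$ in $\binom xm|\gamma$ is divisible by $\omega_{m'}/\omega_m$ in $\Zp[[w]]$.
\end{lemma}
\begin{proof}
Let $j\in\J$ with $m\leq j<m'$. At $w=w_j$ the character $\kappa$ equals $x^j$ on $1+p\Zp$, so $\binom xm|\gamma$ is a polynomial of degree $\leq j$. Hence the coefficient vanishes at $w_j$.
\end{proof}

\subsection{The series $F$}
Let $\Pi=\mat01p0$, and let $\delta_0=1,\delta_1,\dots,\delta_p$ represent $\GL_2(\Zp)/\Iw$. For $i\neq j$ we can write
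\begin{equation}\label{eq:gamma}
\delta_i^{-1}\delta_j\Pi=\mat p{b_{ij}}01\,\beta_{ij}\,\mat10{pc_{ij}}1
\end{equation}
with $0\leq b_{ij}<p$, $c_{ij}\in\Zp$ and $\beta_{ij}\in\Iw$ upper triangular. Modulo $p$ we have $b_{ij}\equiv\delta_i^{-1}\delta_j(\infty)$ and $c_{ij}\equiv-\delta_j^{-1}\delta_i(\infty)$. So $b_{ij}$ runs through $\ZZ/p$ for fixed $i$, and $c_{ij}$ does so for fixed $j$. Define an operator on $(p+1)$-tuples of functions by
\[
(T_0f)_j=\sum_{i\neq j}f_i|\delta_i^{-1}\delta_j\Pi .
\]
Given $t\geq1$, put $d=(p+1)t$ and $T=T_0^{\oplus t}$. On $V_k^d$ we have
\begin{equation}\label{eq:trace}
T=\Pi\circ(R-1),\qquad \operatorname{rank}R\leq t(k+1),
\end{equation}
where $\Pi$ acts componentwise and $R$ is given on each $(p+1)$-tuple by $(Rf)_j=(\sum_if_i|\delta_i^{-1})|\delta_j$.

A matrix $u\in\GL_d(\ZZ[\Iw])$ acts on $d$-tuples of functions; put $U=u\circ T$. Let $\Phi=(1+X)^p-1$. For $0\leq b<p$, the $j$-th Mahler coefficient of $\binom{b+px}{m}$ is the coefficient of $X^m$ in $(1+X)^b\Phi^j$. It vanishes for $j<\lfloor m/p\rfloor$, and is otherwise divisible by $p^{j-\lfloor m/p\rfloor}$. By Lemma \ref{lem:mahler}, the entries of $U$ from Mahler degree $m$ to degree $m'$ therefore have $(p,w)$-adic order at least $\deg\omega_{m'}-\deg\omega_{\lfloor m/p\rfloor}$. So the sums of principal minors converge and define an entire series
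\[
F=\det(1-ZU)=\sum_{i\geq0}c_iZ^i,\qquad c_i\in\Zp[[w]].
\]
We put $c_i=0$ for $i<0$.

\begin{prop}\label{prop:model}
One can choose the $\delta_i$, an even integer $t$ and $u$ so that the following hold.
\begin{enumerate}
\item[(i)] $F_\chi(\zeta Z)$ divides $F$ for some root of unity $\zeta$.
\item[(ii)] For $0\leq k\in\K$, the function $F(w,Z)$ vanishes to order at least $(p-1)t(k+1)/2$ at each of the two points $(w_k,\pm p^{-k/2})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $N'\geq4$ be a multiple of $N$ prime to $p$. The group $\Gamma=\Gamma_1(N')$ is free, say of rank $g$. Put $\Gamma'=\Gamma\cap\Gamma_0(p)$ and take the $\delta_i$ in $\Gamma$. Choose integers with $pa-bN'=1$, and let $\Pi'=\mat{pa}{b}{pN'}{p}\in\Pi\,\Iw$. This matrix normalizes $\Gamma'$.

The augmentation ideal $\mathfrak a$ of $\ZZ[\Gamma]$ is a free right $\ZZ[\Gamma]$-module of rank $g$. Hence
\[
\mathcal H=\operatorname{Hom}_{\Gamma'}(\mathfrak a,V_k)=V_k^{(p+1)g},
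\]
and $R$ is the trace from $\Gamma'$ to $\Gamma$ on $\mathcal H$. We also have $\mathfrak a=\mathfrak a'\oplus\bigoplus_{i=1}^p(\delta_i-1)\ZZ[\Gamma']$, where $\mathfrak a'$ is the augmentation ideal of $\ZZ[\Gamma']$. Applying $\gamma\mapsto\Pi'\gamma\Pi'^{-1}$ to $\mathfrak a'$ and to each copy of $\ZZ[\Gamma']$ gives a semilinear automorphism $\vartheta$ of $\mathfrak a$. Define $A_0$ on $\mathcal H$ by $(A_0\phi)(z)=\phi(\vartheta z)|\Pi'$. On the quotient $H^1(\Gamma',V_k)$ of $\mathcal H$, the operators $R$ and $A_0$ induce the trace and the Atkin--Lehner operator.

Since $p\Pi'^{-1}\in\Pi\,\Iw$, both $A_0$ and $p^kA_0^{-1}$ are given by $\Pi$ followed by an invertible matrix over $\ZZ[\Iw]$ that does not depend on $k$. Put $t=2g$ and define $A$ on $\mathcal H\oplus\mathcal H=V_k^d$ by
\[
A(\phi,\phi')=(A_0\phi',\,p^kA_0^{-1}\phi).
\]
Then $A=u\circ\Pi$ with $u\in\GL_d(\ZZ[\Iw])$ independent of $k$, and $U=A(R-1)$ on $V_k^d$.

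We have $A^2=p^k$, and $A$ is conjugate to $-A$. So $U\mp p^{k/2}=AR-(A\pm p^{k/2})$ has rank at most $t(k+1)+d(k+1)/2$ on $V_k^d$. Its kernel has dimension at least $(p-1)t(k+1)/2$. In a basis containing a basis of this kernel, that many columns of $1-ZU$ vanish at the point in question. This proves (ii).

The Eichler--Shimura map embeds $M_{k+2}(\Gamma_0(Np),\chi)$ in $H^1(\Gamma',V_k)$, compatibly with double cosets. On the image, $(R-1)A_0=U_p$ and $A_0^2=p^k\epsilon$, where $\epsilon=\chi(\Pi'^2/p)$. Choose $\zeta$ with $\zeta^2=\epsilon^{-1}$. On the pairs $(f,\zeta f)$, the operator $U$ acts as $\zeta A_0(R-1)$, which is conjugate to $\zeta U_p$. So the factor of slope $<k+1$ of $F_\chi(w_k,\zeta Z)$ divides $F(w_k,Z)$.

We conclude as in \cite{Che05}. The zero locus of an irreducible factor $Q$ of $F_\chi(\zeta Z)$ contains an affinoid that is finite flat over a disc around an integral weight. The slope is bounded on it. All but finitely many of its rigid points are \'etale over $\W$ and lie on no other component of the zero locus of $F\cdot F_\chi(\zeta Z)$. At such a point of large weight $k\in\K$, the multiplicity of $Q$ in either series is the order of vanishing in $Z$. This proves (i).
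\end{proof}

We fix these choices. By (i), when Lemma \ref{lem:sep} applies to $F$, the corresponding part of the eigencurve is also open, closed and finite.

\section{Non-integral weights}

For an integer $\nu\geq1$, let
\[
\W_\nu=\{y\in\W: v_y(w-w_j)<\nu+v(q)\text{ for all }j\in\J\}.
\]
It is the complement of finitely many closed discs, so it is open and connected. As $\K$ is dense in $\J$, these discs shrink to the closure of the integral weights when $\nu\to\infty$.

Let $y\in\W_\nu$ and write $v=v_y$. For $x\geq0$, the set $\{j\in\J:v(w-w_j)>x\}$ is empty or a residue class modulo a divisor of $p^\nu$. It is empty for $x\geq\nu+v(q)$. Its density is at most $1/v(q)$, and at most $p^{-i-1}$ if $x\geq v(q)+i$ with $i\geq0$. So $v(\omega_{m+1}/\omega_m)$ has period $p^\nu$; let $r=r(y)$ be its mean. Integrating over $x$ gives
\begin{equation}\label{eq:r}
0<r\leq1+p^{-1}+\dots+p^{-\nu},\qquad |v(\omega_m)-mr|\leq\nu+2 .
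\end{equation}
The same computation gives $r(\eta(a,\nu))=1+p^{-1}+\dots+p^{-\nu}$; this point lies in $\W_{\nu+1}$.

\begin{theorem}\label{thm:exact}
Let $n$ be a positive multiple of $p^{3\nu+7}$ and $\ell=n/p$. For all $y\in\W_\nu$ and $\iota\in\ZZ$,
\[
v_y(c_{dn+\iota})\geq\Big(\frac{dn}2+\iota\Big)(n-\ell)\,r(y).
\]
The set of $\iota$ for which equality holds is nonempty and independent of $y$.
\end{theorem}

\subsection{Two lattices}
Fix $y\in\W_\nu$ and work over its completed residue field. We identify the basis dual to $\binom xm$ with the monomials $X^m$. The transpose of $\mat pb01$ is then $f(X)\mapsto(1+X)^bf(\Phi)$. Let $\M$ and $\M'$ be the completed spans, over the valuation ring, of
\[
X^m/\omega_m\quad(m\geq0)\qquad\text{and}\qquad X^b\Phi^j/\omega_j\quad(0\leq b<p,\ j\geq0)
\]
respectively. Since $\Phi^j\in X^j\ZZ[X]$, we have $\M'\subset\M$. By Lemma \ref{lem:mahler}, $\Iw$ preserves $\M$. So by \eqref{eq:gamma}, the transposes of $T$ and $U$ map $\M^d$ into $\M'^d$.

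Let $v_1$ be the Gauss valuation on Laurent series converging on the circle $v(X)=r/p$. By \eqref{eq:r}, we have $\Phi=X^p(1+\varepsilon)$ with $\varepsilon\in X^{-1}\ZZ[X^{-1}]$ and
\[
v_1(\varepsilon)\geq1-(p-1)r/p\geq p^{-\nu-1}.
\]
Hence the $X^b\Phi^j/\omega_j$ with $0\leq b<p$ and $j\in\ZZ$ form an orthogonal basis, and
\begin{equation}\label{eq:comm}
-\nu-2\leq v_1(X^b\Phi^j/\omega_j)\leq\nu+3 .
\end{equation}

\begin{lemma}\label{lem:crude}
For $a\in\overline\K$, an integer $\nu\geq2$, $y\in B(a,\nu)$ and $h\geq0$,
\[
L_F(y,h)\leq dh^2/2+O(p^{-\nu}h^2+\nu h+\nu^2).
\]
In particular $L'_F(y,h)=O(h+1)$ on $B(a,2)$.
\end{lemma}
\begin{proof}
We may take $y=\eta(a,\nu)$. By \eqref{eq:r} and \eqref{eq:comm}, the coefficient of $X^m/\omega_m$ in any element of $\M'$ has valuation at least $(1-1/p)rm-O(\nu)$, and $(1-1/p)r=1-p^{-\nu-1}$. So $L_F(y,h)$ is at most $d\sum_{m\geq0}\max(0,h-(1-p^{-\nu-1})m+O(\nu))$. The last assertion follows by convexity.
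\end{proof}

Let $n,\ell$ be as in Theorem \ref{thm:exact}, and put $\varpi=\omega_n/\omega_\ell$. Since $v(\omega_m)-mr$ has period $p^\nu$,
\begin{equation}\label{eq:det}
v(\varpi)=(n-\ell)r,\qquad \sum_{0\leq m<n}v(\omega_m/\omega_{\lfloor m/p\rfloor})=\tfrac12n(n-\ell)r .
\end{equation}
We use the subscripts $<n$ and $\geq n$ for the elements of a lattice that involve only these powers of $X$.

\begin{lemma}\label{lem:split}
We have $\M'=\M'_{<n}\oplus\M'_{\geq n}$, with $\varpi\M_{<n}\subset\M'_{<n}$ and $\M'_{\geq n}\subset\varpi\M_{\geq n}$.
\end{lemma}
\begin{proof}
Let $\widetilde\M$ be the completed span of all $X^b\Phi^j/\omega_j$ with $j\in\ZZ$. As $p^{3\nu+6}\mid\ell$, the binomial theorem gives
\[
v_1\big((1+\varepsilon)^{\pm\ell}-1\big)\geq\min_{i\geq0}\,(3\nu+6-i+p^{i-\nu-1})\geq2\nu+5 .
\]
By \eqref{eq:comm}, $(1+\varepsilon)^{\pm\ell}$ preserves $\widetilde\M$. By periodicity $\Phi^\ell\widetilde\M=\omega_\ell\widetilde\M$. Hence $X^n\widetilde\M=\omega_\ell\widetilde\M$.

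The basis vectors with $j<0$ involve only negative powers of $X$. So $\widetilde\M$ is stable under truncation at degree $0$, and therefore under truncation at degree $n$. This gives the direct sum, and
\[
\M'_{\geq n}=X^n\omega_\ell^{-1}\M'\subset X^n\omega_\ell^{-1}\M=\varpi\M_{\geq n}.
\]
For $1\leq i\leq n$, the series $X^{-i}=\Phi^{-i}(\Phi/X)^i$ is an integral combination of the $X^b\Phi^j$ with $j\geq-i$. So $X^{-i}/\omega_{-i}\in\widetilde\M$. Multiplying by $X^n/\omega_\ell$ and using $|\omega_{n-i}|=|\omega_n\omega_{-i}|$, we get $\varpi X^{n-i}/\omega_{n-i}\in\M'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}
By Lemma \ref{lem:split}, the transpose of $\varpi^{-1}U$ maps $\M^d$ into $(\varpi^{-1}\M'_{<n}\oplus\M_{\geq n})^d$, and this lattice contains $\M^d$. The bases of $\M'_{<n}$ and $\M_{<n}$ differ by a triangular matrix, so by \eqref{eq:det} the index has valuation $dn(n-\ell)r/2$. Hence every minor of $\varpi^{-1}U$ has valuation at least $-dn(n-\ell)r/2$. This is the asserted inequality.

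By \eqref{eq:det}, its right side is the valuation of a unit on $\W_\nu$. By the maximum principle on the connected open set $\W_\nu$, equality for a given $\iota$ holds either everywhere or nowhere. It remains to find one point where it holds for some $\iota$.

Take $\kappa=x^k\psi\in\W$, with $k+1=n/p^2$ and $\psi$ of conductor $p^3$. This point lies in $\W_\nu$ and has $r=1/(p(p-1))$, so $v(\varpi)=k+1$. Let $\mathcal L_i$ be the space of functions that are polynomial of degree $\leq k$ on each class modulo $p^i$. We measure determinants with respect to the lattices defined by polynomials with integral coefficients. The space $\mathcal L_2$ has dimension $n$, and $\mathcal L_2^d$ is stable under $T$ and $u$. The dual of $\mathcal L_2$ is the quotient of $\M[1/p]$ by $((1+X)^{p^2}-1)^{k+1}$. So $\det(1-ZU\,|\,\mathcal L_2^d)$ divides $F$ at this weight \cite{Ser62}. It suffices to show that
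\[
v\big(\det(U\,|\,\mathcal L_2^d)\big)=dn(k+1)/2,
\]
since then $L_F(\kappa,k+1)\geq dn(k+1)/2$.

The determinant of $u$ is a unit. By \eqref{eq:gamma}, $T_0$ is a composite of three maps.
\begin{itemize}
\item The first is $p+1$ copies of $\mathcal L_2\to\mathcal L_1^p$, $f\mapsto(f(b+px))_b$. Each has determinant of valuation $p^2k(k+1)/2=nk/2$.
\item The second is given by the $\beta_{ij}$ and a permutation of the factors. It is unimodular.
\item The third is a sum of $p+1$ maps $\mathcal L_1^p\to\mathcal L_2$ of the form $(f_c)\mapsto\sum_cf_c|\mat10{pc}1$, where $c$ runs through representatives of $\ZZ/p$.
\end{itemize}
Up to the unimodular action of $\mat10{pc}1$ on $V_k$, a map of the last kind is $k+1$ copies of $(f_c)\mapsto\sum_c\psi(1+pcx)f_c(x)$, with $f_c$ constant modulo $p$. On each class $x=x_0+pz$ its matrix is $(\psi(1+pcx_0)\psi(1+p^2)^{cz})_{c,z}$. Up to units this is the Vandermonde matrix of the $p$-th roots of unity, whose determinant has valuation $p/2$. So each such map contributes $(k+1)p^2/2=n/2$. The total is $d(nk/2+n/2)$, as required. \qed

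\section{Expansion near the integral weights}

Put $\sigma=1/(2p^2)$, and fix an integer $\nu_0\geq2$ with $p^{-\nu_0}\leq\sigma/16$. In this section $a\in\overline\K$, $n$ is a positive multiple of $(p-1)p^{3\nu_0+10}$, and $\ell=n/p$. Put
\[
e(k)=k+1-2n,\qquad \mu(k)=\min\big(dn-t(k+1),\ pt(k+1)-dn\big).
\]
The first entry is the smaller one when $e(k)>0$. Let
\[
\I_n=\{k\in\K:\mu(k)\geq0\}=\{k\in\K:(p+1)\ell\leq k+1\leq(p+1)n\},
\]
\[
G=\prod_{k\in\I_n}(qs-qk)^{\mu(k)},\qquad D=\prod_{k\in\I_n}(qs-qk)^{\sgn e(k)},\qquad \theta_\iota=\frac{c_{dn+\iota}}{GD^\iota}.
\]

\begin{lemma}\label{lem:GD}
Let $y\in B(a,\nu_0)\cap\W_\nu$, and suppose $p^{3\nu+7}\mid n$. Then $v_y(D)=(n-\ell)r$ and $v_y(G)=\frac{dn}{2}(n-\ell)r$. Consequently $v_y(\theta_\iota)\geq0$ for all $\iota$, with equality for some $\iota_0$ independent of $y$.
\end{lemma}
\begin{proof}
The function equal to $v_y(w-w_k)$ on $\K$ and to $0$ on $\ZZ\smallsetminus\K$ has period $(p-1)p^\nu$ and mean $r/(p-1)$. The numerator and denominator of $D$ run over intervals of lengths $(p-1)n$ and $(p-1)\ell$, which gives $v_y(D)$. The three break points of the piecewise linear function $\max(\mu,0)$ are congruent modulo the period. So this function has the same sum over every residue class. Its total sum is $(p-1)dn(n-\ell)/2$, which gives $v_y(G)$. Now apply Theorem \ref{thm:exact}.
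\end{proof}

On $B(a,\nu_0)$ we use the Banach space with orthonormal basis $p^{m+\lfloor m/p\rfloor}x^m/m!$, $m\geq0$. The group $\Iw$ acts on it by integral matrices. This is clear for upper triangular matrices. The matrix $\mat10{pc}1$ sends $x^m$ to $x^m(1+pcx)^{s-m}$, so its entry from degree $m$ to degree $m+j$ is
\[
c^j\binom{s-m}{j}\cdot\frac{(m+j)!}{m!}\,p^{\lfloor m/p\rfloor-\lfloor(m+j)/p\rfloor}.
\]
This has valuation at least $-\sum_{i>\nu_0}\lfloor j/p^i\rfloor+\sum_{i\geq2}\lfloor j/p^i\rfloor\geq0$. By \eqref{eq:gamma}, $T$ is compact on this space.

Put $\tau=1+1/p$. The basis dual to $x^m/m!$ is $\log(1+X)^m$, and $\log(1+X)$ is an isometric coordinate on the disc $v(X)\geq\tau-\sigma$ because $\tau-\sigma>1/(p-1)$. So the Mahler basis is orthogonal for an equivalent norm, and the Fredholm series of $U$ on this space is again $F$.

Index the basis for $d$-tuples by pairs $(i,m)$, and let $S_0$ be the set of pairs with $m<n$. Let $\alpha=(S,S')$ be a pair of finite index sets of the same size $dn+\iota$; we write $\iota=\iota(\alpha)$. The \emph{offsets} of $\alpha$ are the numbers $|m-n|$, one for each element of the symmetric difference $S\triangle S_0$ and one for each element of $S'\triangle S_0$. Let $\|\alpha\|$ be their sum. Each integer occurs at most $4d$ times as an offset, so
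\begin{equation}\label{eq:iota}
\iota(\alpha)^2=O(\|\alpha\|+1).
\end{equation}
Let $T_\alpha$ be the minor of $T$ with source $S$ and target $S'$, and $u_\alpha$ the minor of $u$ with source $S'$ and target $S$. Then $|u_\alpha|\leq1$, and the Cauchy--Binet formula gives
\[
\theta_\iota=\sum_{\iota(\alpha)=\iota}\xi_\alpha,\qquad \xi_\alpha=(-1)^{dn+\iota}\frac{u_\alpha T_\alpha}{GD^\iota}.
\]

\begin{lemma}\label{lem:size}
At $\eta(a,\nu_0)$ we have $v(\xi_\alpha)\geq\sum_b(\sigma b-1)-O(1)$, where $b$ runs through the offsets of $\alpha$.
\end{lemma}
\begin{proof}
Enlarge the field so that its value group is $\mathbb R$. Let $\E_x$ be the unit ball of the ring of functions on the disc $v(X)\geq x$. At our point $r/p<\tau-\sigma<\tau+\sigma<r$, so the transpose of $T$ factors as
\[
\E_{\tau+\sigma}^d[1/p]\to\M^d[1/p]\to\M'^d[1/p]\to\E^d_{\tau-\sigma}[1/p].
\]
The middle map is integral. By Lemma \ref{lem:split}, the two outer maps are block diagonal for the degrees $<n$ and $\geq n$. By \eqref{eq:r} and \eqref{eq:comm}, after a bounded change of norms they multiply the $m$-th basis vector by a scalar of valuation $m\beta$. Here $\beta=r-\tau-\sigma>0$ for the first map and $\beta=\tau-\sigma-r/p>0$ for the last.

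Divide such a map by a scalar of valuation $n\beta$. Then all minors of the second block, and of the inverse of the first block, have valuation $\geq-O(1)$. By Jacobi's formula, the minors of size $dn+\iota$ of the original map therefore have valuation at least $\iota n\beta-O(1)$ plus that of the determinant of the first block. By \eqref{eq:det}, the minors of size $dn+\iota$ of the composite, in any orthonormal bases, have valuation at least
\[
\Big(\frac{dn}2+\iota\Big)(n-\ell)r-2\sigma\Big(\iota n+\sum_{S_0}m\Big)-O(1).
\]
Take the bases formed by multiples of $\log(1+X)^m$. Replacing both $\tau+\sigma$ and $\tau-\sigma$ by $\tau$ adds
\[
\sigma\Big(\sum_Sm+\sum_{S'}m\Big)=2\sigma\Big(\iota n+\sum_{S_0}m\Big)+\sigma\|\alpha\|
\]
to the valuation of the minor indexed by $\alpha$. Replacing $\tau m$ by $m+\lfloor m/p\rfloor$ changes it by at most $1$ for each offset. We conclude by Lemma \ref{lem:GD}.
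\end{proof}

\begin{lemma}\label{lem:corank}
For $0\leq k\in\K$,
\[
\ord_{s=k}T_\alpha\geq\mu(k)+\iota\sgn e(k)-\#\{\text{offsets $b$ with }2b+1\geq|e(k)|\}.
\]
\end{lemma}
\begin{proof}
Let $S_1$ be the set of $(i,m)\in S$ with $m\leq k$ and $(i,k-m)\notin S'$. At weight $k$, $\Pi$ sends $x^m$ to a multiple of $x^{k-m}$. By \eqref{eq:trace}, the columns of our submatrix indexed by $S_1$ span a space of dimension at most $t(k+1)$. So the order of vanishing is at least $|S_1|-t(k+1)$.

Suppose $e(k)\geq0$. Then
\[
|S_1|\geq dn+\iota-\#\{(i,m)\in S:m\geq k/2\}-\#\{(i,m)\in S':m\geq k/2\}.
\]
The subtracted elements lie outside $S_0$, and their offsets satisfy $2b+1\geq e(k)$. This settles the case $e(k)>0$. For $e(k)=0$, use in addition $\iota=|S\smallsetminus S_0|-|S_0\smallsetminus S|$.

Suppose $e(k)<0$. At least $d(k+1)-|S'|$ pairs $(i,m)$ have $m\leq k$ and $(i,k-m)\notin S'$. Removing those outside $S$, we get
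\[
|S_1|\geq d(k+1)-dn-\iota-\#\{(i,m)\notin S:m\leq k/2\}-\#\{(i,m)\notin S':m\leq k/2\}.
\]
The subtracted elements lie in $S_0$, and their offsets satisfy $2b>|e(k)|$.
\end{proof}

\begin{prop}\label{prop:term}
The poles of $\xi_\alpha$ on $B(a,\nu_0)$ lie among the $k\in\I_n$ with $|e(k)|\leq2\|\alpha\|+1$. If $y\in B(a,\nu_0)$ and $H\geq1$ satisfy
\begin{equation}\label{eq:adm}
v_y(s-k)\leq H+\sigma|e(k)|/8
\end{equation}
for all these $k$, then $v_y(\xi_\alpha)\geq\sigma\|\alpha\|/4-O(H^2)$.
\end{prop}
\begin{proof}
For each offset $b$, multiply $\xi_\alpha$ by the product of $(s-k)/p^{\nu_0}$ over the $k\in\I_n\cap B(a,\nu_0)$ with $|e(k)|\leq2b+1$. By Lemma \ref{lem:corank} the result is holomorphic, so the bound of Lemma \ref{lem:size} holds for it at $y$. The $k$ attached to $b$ lie among $4b+3$ consecutive integers. Counting them in discs around $y$ shows that the product attached to $b$ has valuation at most
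\[
(4b+3)p^{-\nu_0}+\max_kv_y(s-k)\leq\sigma b/2+H+1 .
\]
Thus $v_y(\xi_\alpha)\geq\sum_b(\sigma b/2-H-2)-O(1)$. Each value of $b$ occurs at most $4d$ times, so $\sum_b(\sigma b/4-H-2)\geq-O(H^2)$.
\end{proof}

\section{A lower bound at every weight}

\begin{prop}\label{prop:lower}
There is a constant $C_0$ such that for every $a\in\overline\K$ and every real $h\geq C_0$ there is an integer $n\in[h,h+\sqrt h]$, as in \S4, with the following property. If
\begin{equation}\label{eq:hyp}
v(a-k)\leq(\log h)^2\qquad\text{for all }k\in\I_n,
\end{equation}
then \eqref{eq:adm} holds at $y=a$ with $H=C_0$ for all $k\in\I_n$, and $v(\theta_\iota(a))\leq C_0$ for some $\iota$.
\end{prop}

By Proposition \ref{prop:term} and \eqref{eq:iota}, such an $\iota$ is $O(1)$. The proof occupies this section. As $\overline\K$ is compact, it suffices to treat the $a$ in some neighbourhood of a given $a_*\in\overline\K$. We use a large integer $\nu$, depending on $a_*$, put $M=3\nu^3+10$, and assume $v(a-a_*)\geq M+2$. We take $h$ large in terms of $\nu$. Implied constants may depend on $a_*$, but not on $\nu$, $a$ or $h$.

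\subsection{Choice of $\nu$ and $n$}
We choose $\nu$ so that $B(a_*,\nu)$ contains no integer $i\neq a_*$ with $|i|\leq\nu^8$. There are arbitrarily large such $\nu$. Otherwise we would have such an integer $i_\nu$ for every large $\nu$. The congruence $i_{\nu+1}\equiv i_\nu\bmod p^\nu$ would force $i_{\nu+1}=i_\nu$, and hence $i_\nu=a_*$.

Let $z\in[0,p^{M+2})$ be the integer congruent to $a+1-2p^M$ modulo $p^{M+2}$, and let $J=\lfloor\frac13\log_ph\rfloor$. Choose $n\in[h,h+\sqrt h]$ divisible by $p-1$ with
\[
a+1-2n\equiv z+\frac{p^{M+2}}{p+1}\pmod{p^J}.
\]
Then $v(n)=M$. For $e\in\ZZ$, the integer $(p+1)(z-e)+p^{M+2}$ is nonzero and has archimedean absolute value at most $p^{M+4}(|e|+1)$. Since $a-k=a+1-2n-e(k)$, it follows that
\[
v(a-k)\leq M+4+\log_p(|e(k)|+1)\qquad\text{if }|e(k)|\leq8(\log h)^2/\sigma .
\]
For the other $k\in\I_n$, the hypothesis \eqref{eq:hyp} gives $v(a-k)\leq\sigma|e(k)|/8$. So \eqref{eq:adm} holds with $H=M+O(1)$ at $a$, and hence at every $\eta(a,x)$.

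A superscript $\natural$ on a sum over $\alpha$ will mean that we keep only the finitely many terms with $\|\alpha\|\leq\nu^7$. By Proposition \ref{prop:term},
\begin{equation}\label{eq:tail}
v(\theta_\iota-\theta^\natural_\iota)\geq\sigma\nu^7/5\qquad\text{at $a$ and at all $\eta(a,x)$ with $x\geq\nu_0$}.
\end{equation}
Lemma \ref{lem:GD}, applied on $\W_{\nu^3+1}$, therefore gives an index $\iota_0$ such that
\begin{equation}\label{eq:unit}
v(\theta_\iota^\natural)\geq0\ \text{ for all }\iota,\qquad v(\theta^\natural_{\iota_0})=0\qquad\text{at $\eta(a,x)$ for }\nu\leq x\leq\nu^3 .
\end{equation}
A pole of one of the retained terms has the form $2n+i$ with $i\in\K$ and $|i|\leq\nu^8$. By the choice of $\nu$, it can lie in $B(a,\nu)$ only if $i=a_*$.

If $a_*\notin\K$, then $\theta^\natural_{\iota_0}$ is holomorphic on $B(a,\nu)$. It has norm $1$ on two concentric discs, so $v(\theta_{\iota_0}^\natural(a))=0$. By \eqref{eq:tail}, this proves the proposition near $a_*$.

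\subsection{A rational curve through the $p$-new points}
Suppose now that $a_*\in\K$. Put
\[
k=2n+a_*,\qquad e=e(k)=a_*+1,\qquad k_1=k+(p-1)n,\qquad k_2=k-(p-1)\ell .
\]
Then $k,k_1,k_2\in\K$, $\mu(k_1)=-te$ and $\mu(k_2)=pte$. Let $G^\flat$ and $D^\flat$ be obtained from $G$ and $D$ by deleting the factors at $k,k_1,k_2$, as far as they occur. For each sign of $e$, the deleted exponents add up to $E=(p-1)t(n+e)$ in $G$ and to $0$ in $D$. Hence
\[
R_0=\frac{G}{G^\flat(qs-qk)^E}\qquad\text{and}\qquad R_1=\frac{D}{D^\flat}
\]
are products of $O(1)$ factors $((s-k_i)/(s-k))^{\pm1}$. Put $\psi_\alpha=R_0R_1^\iota\xi_\alpha$, where $\iota=\iota(\alpha)$. Near each of $k_1$ and $k_2$, this is $u_\alpha T_\alpha$ times a unit. Moreover
\begin{equation}\label{eq:Psi}
\sum_\alpha\psi_\alpha(s)Y^\iota=\frac{F(s,Y/D^\flat)\,(D^\flat/Y)^{dn}}{G^\flat\,(qs-qk)^E}.
\end{equation}

The points of Proposition \ref{prop:model}(ii) are $(s,Y)=(k,\pm Y_0)$, where $Y_0=p^{-k/2}D^\flat(k)$. Put $n'=(p-1)n/q'$. The factors in the numerator of $D^\flat(k)$ have the same valuations as the $qq'i$ with $0<i<n'$. Those in the denominator correspond to $0<i<n'/p$. So
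\[
v(D^\flat(k))=(n'-n'/p)\,v(qq')+n'/p-1=n-1,
\]
and $v(Y_0)=-(e+1)/2=O(1)$.

Extend the field by a unit $Y_1$ whose residue is transcendental over $\overline{\mathbb F}_p$, and put $Y_2=pY_0^2/Y_1$. The points $\pm Y_0,Y_1,Y_2$ and their differences have valuation $O(1)$. Define
\[
s(Y)=k+(p-1)n\,\frac{Y^2-Y_0^2}{(Y-Y_1)(Y-Y_2)} .
\]
Then $s(\pm Y_0)=k$, $s(\infty)=k_1$ and $s(0)=k_2$. The set
\[
\mathcal Y=\{Y\in\mathbb P^1:v(s(Y)-k)\geq\nu^3/4\}
\]
is a closed annulus, the complement of two small open discs around $Y_1$ and $Y_2$. Its two \emph{collars} are the parts where $v(s(Y)-k)\leq\nu^3/4+1$. Put
\[
g_\alpha(Y)=(Y^2-Y_0^2)^{(p-1)te/2}\,Y^{\iota-pte}\,\psi_\alpha(s(Y)),\qquad g^\natural=\sum_{\|\alpha\|\leq\nu^7}g_\alpha .
\]

\begin{lemma}\label{lem:holo}
The function $g^\natural$ is holomorphic on $\mathcal Y\smallsetminus\{\pm Y_0\}$. The sum $g^{\rm pol}$ of its principal parts at $\pm Y_0$ has valuation at least $\sigma\nu^7/5$ wherever $v(Y-Y_0)\leq\nu$ and $v(Y+Y_0)\leq\nu$.
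\end{lemma}
\begin{proof}
Let $\|\alpha\|\leq\nu^7$. The only possible pole of $\psi_\alpha$ in $B(a,\nu)$ is $k$. Both $|e(k_1)|$ and $|e(k_2)|$ exceed $2\nu^7+1$. So by Lemma \ref{lem:corank}, $\psi_\alpha$ vanishes to order at least $\iota-te$ at $k_1$ and at least $pte-\iota$ at $k_2$. These are exactly the orders needed for $g_\alpha$ to be holomorphic at $\infty$ and at $0$. This proves the first assertion.

By Proposition \ref{prop:term}, the full sum $\sum_\alpha g_\alpha$ converges uniformly on every sufficiently small circle around $\pm Y_0$. By \eqref{eq:Psi} and Proposition \ref{prop:model}(ii), its order at $\pm Y_0$ is at least
\[
\tfrac12(p-1)te+\tfrac12(p-1)t(2n+e)-E=0 .
\]
So $-g^{\rm pol}$ is the sum of the principal parts of the $g_\alpha$ with $\|\alpha\|>\nu^7$.

Fix such an $\alpha$ and put $\lambda=\nu+\lceil\log_p\|\alpha\|\rceil$. On the disc $v(Y\mp Y_0)\geq\lambda$ we have $v(s(Y)-k)=M+v(Y\mp Y_0)+O(1)$. On the other hand, every $k'\neq k$ with $|e(k')|\leq2\|\alpha\|+1$ satisfies $v(k'-k)\leq\lambda$. So $g_\alpha$ has no pole on this disc other than its centre. At the Gauss point of the disc, Proposition \ref{prop:term} applies with $H=M+\lambda+O(1)$. With \eqref{eq:iota} it gives
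\[
v(g_\alpha)\geq\sigma\|\alpha\|/4-O((M+\lambda)^2)-O(\lambda\|\alpha\|^{1/2})\geq\sigma\|\alpha\|/5 .
\]
The principal part of $g_\alpha$ satisfies the same bound wherever $v(Y\mp Y_0)\leq\lambda$.
\end{proof}

\begin{lemma}\label{lem:collar}
On each collar of $\mathcal Y$, the valuation of $g^\natural$ is constant and at most $O(\nu)$.
\end{lemma}
\begin{proof}
The functions $\psi^\natural_\iota=R_0R_1^\iota\theta_\iota^\natural$ are holomorphic on the annulus $\nu\leq v(s-k)\leq\nu^3$. There $|R_0|=|R_1|=1$ and $\eta(k,x)=\eta(a,x)$, so they satisfy \eqref{eq:unit}. At $x=\nu$, Proposition \ref{prop:term} with $H=\nu$ and \eqref{eq:iota} give $v(\psi_\iota^\natural)\geq2c'\iota^2-O(\nu^2)$ for a constant $c'>0$. In particular $\iota_0=O(\nu)$.

The valuation at $\eta(k,x)$ is a concave function of $x$. So it is at least $c'\iota^2-O(\nu^2)$ for $\nu\leq x\leq\nu^3/2$. Let $\psi_\iota^0\in\Qp$ be the constant term of the Laurent expansion of $\psi_\iota^\natural$ in $s-k$. It follows that
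\[
v(\psi_\iota^\natural-\psi_\iota^0)\geq c'\iota^2+\nu^3/5\qquad\text{for }\nu^3/4\leq v(s-k)\leq\nu^3/4+1 .
\]
In particular $v(\psi^0_{\iota_0})=0$.

Since the residue of $Y_1$ is transcendental, the finite sum $\sum_\iota\psi^0_\iota Y^\iota$ has constant valuation on the disc $|Y-Y_i|<|Y_i|$ for $i=1,2$, namely
\[
\min_\iota\big(v(\psi_\iota^0)+\iota v(Y_i)\big)\leq\iota_0v(Y_i)=O(\nu).
\]
On the collars, it differs from $\sum_\iota\psi_\iota^\natural(s(Y))Y^\iota$ by a function of valuation at least $\nu^3/6$. The remaining factor of $g^\natural$ has constant valuation $O(1)$ on each collar.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:lower}]
By the two lemmas, $g^\natural-g^{\rm pol}$ is holomorphic on the annulus $\mathcal Y$ and has constant nonzero absolute value on each collar. The logarithm of its Gauss norm is convex, with slope zero at both ends. So its constant Laurent coefficient dominates, and its valuation is constant on $\mathcal Y$ and at most $O(\nu)$.

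Let $Y_a$ be a solution of $s(Y)=a$, that is, of
\[
(k_1-a)Y^2+(a-k)(Y_1+Y_2)Y-pY_0^2(a-k_2)=0 .
\]
The valuations of $a-k$, $a-k_1$ and $a-k_2$ lie in $[M-1,M+1]$. So $Y_a\in\mathcal Y$ and $v(Y_a)=O(1)$. The formula for $s(Y)$ shows that $v(Y_a\pm Y_0)=O(1)$ as well. By Lemma \ref{lem:holo}, we get $v(g^\natural(Y_a))\leq O(\nu)$.

The numbers $R_0(a)$ and $R_1(a)$ have valuation $O(1)$, and only indices $\iota=O(\nu^4)$ occur in $g^\natural$. Hence $v(\theta^\natural_\iota(a))\leq O(\nu^4)$ for some $\iota$. By \eqref{eq:tail}, the same holds for $\theta_\iota(a)$. This bound does not depend on $a$ or $h$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Finite components}

\begin{proof}[Proof of Theorem \ref{thm:decomp} and Theorem \ref{main}(2)]
The set $V$ lies in some $\W_\nu$, and so does any closed disc without integral weights. Let $n$ be a positive multiple of $p^{3\nu+7}$. By Theorem \ref{thm:exact}, the number of slopes of $F$ that are at most $v_y(\omega_n/\omega_\ell)=(n-\ell)r(y)$ is independent of $y\in\W_\nu$. By Lemma \ref{lem:sep}, the corresponding part of $\pi^{-1}(\W_\nu)$ is open, closed and finite over $\W_\nu$. As $n$ grows these parts increase, and they exhaust $\pi^{-1}(\W_\nu)$ because $r>0$.
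\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By (2), and since we may decrease $c$, we can assume that $B=B(a,j)$ with $a\in\overline\K$ and $j$ large. Then $\rho=|q|p^{-j}$. Put $j'=\lfloor j\rfloor-C_2$, where the integer $C_2$ is chosen below.

Apply Proposition \ref{prop:lower} with $h=p^{j'-3}$ and with $h=p^{j'-6}$. In both cases $\I_n\subset[h,p^3h)$, and only one integer in $[0,p^{j'})$ lies in $B(a,j')$. So in one of the two cases $\I_n$ does not meet $B(a,j')$. Then \eqref{eq:hyp} holds, and $|s-k|$ is constant on $B(a,j')$ for each $k\in\I_n$.

By Propositions \ref{prop:term} and \ref{prop:lower}, there is a constant $C_1$, independent of $C_2$, such that all $\theta_\iota$ are holomorphic of valuation $\geq-C_1$ on $B(a,j')$, and $v(\theta_\iota(a))\leq C_1$ for some $\iota$. Take $C_2>2C_1$. Then $v(\theta_\iota-\theta_\iota(a))>C_1$ on $B$ for all $\iota$. So the set of indices that minimize $v_y(\theta_\iota)$ is independent of $y\in B$, and these indices are $O(1)$.

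It follows that the number of slopes of $F$ that are at most $v(D(a))$ is constant on $B$, and equal to $dn+O(1)$. By Lemma \ref{lem:sep}, the part of $\pi^{-1}(B)$ of slope $\leq v(D(a))$ is open, closed and finite over $B$. By Lemma \ref{lem:crude}, $n=O(v(D(a))+1)$. Since $n\geq p^{j'-6}$, we get $v(D(a))+1\geq c/\rho$ for a suitable $c>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DL}]
The weight $w$ and the $U_p$-eigenvalue are bounded functions on the punctured disc, so they extend over the puncture. The punctured disc of radius $p^{-j}$ therefore has its weights in a closed disc of radius $p^{-j}$, and it contains points of slope $O(j)$. It is connected, so for large $j$ Theorem \ref{main}(1) shows that the slope is bounded on it. Thus it maps into an affinoid of the eigencurve. Functions on this affinoid pull back to bounded functions, which extend over the puncture.
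\end{proof}

\subsection{Components of infinite degree}
For real $x$, write $x_-=x/(p+1)$ and $x_+=px/(p+1)$. We need the following estimate, which reflects the distribution of slopes observed by Gouv\^ea \cite{Gou01}; compare \cite{LTXZ}.

\begin{lemma}\label{lem:asymp}
Let $K$ be large, and let $a\in\K$ with $-2K\leq a\leq2K$. Let $h\in[K/(10p),10K]$. If $a>0$, assume $h\notin(a_-,a_+)$. Then $L_F(a,h)\geq dh^2/2-O(K\log K)$.
\end{lemma}
\begin{proof}
We have $a\in\I_n$ only if $(a+1)_-\leq n\leq(a+1)_+$. So Proposition \ref{prop:lower}, applied to a suitable number $h+O(\sqrt K)$, gives $n=h+O(\sqrt K)$ with $a\notin\I_n$. Then $v(a-k)=O(\log K)$ on $\I_n$, so \eqref{eq:hyp} holds.

Each residue class modulo $(p-1)p^i$ in $\K$ receives its proportional share of the exponents of $D$ up to $O(1)$, and of those of $G$ up to $O(K)$. Summing over $i=O(\log K)$ gives the formulas of Lemma \ref{lem:GD} with $r=p/(p-1)$, up to errors:
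\[
v(D(a))=n+O(\log K),\qquad v(G(a))=dn^2/2+O(K\log K).
\]
Hence $v(c_{dn+\iota}(a))\leq dn^2/2+O(K\log K)$ for some $\iota=O(1)$. This coefficient gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Shrinking $B$, we may assume that $B=B(a,j)$, where $j\geq\nu_0$ is an integer, $p^j=O(1/\rho)$, and $a\in\K$ satisfies $-q'p^j\leq a<0$. Let $K$ be a real number such that $K/p^j$ exceeds a large constant. Put
\[
\lambda=K(p^j/K)^{1/4},\qquad \nu=\lceil(j+\log_pK)/2\rceil,
\]
and choose $k\in\K\cap B(a,\nu)$ with $K\leq k\leq K+q'p^\nu$. Then $k=K+O(\lambda)$. Below, $h$ ranges over $[K/(10p),10K]$.

By Lemmas \ref{lem:crude} and \ref{lem:asymp}, we have $L_F(y,h)=dh^2/2+O(\lambda^2)$ for $y=a$ and $y=\eta(a,\nu)$. The same holds for $y=k$ if $h\notin(k_-,k_+)$. If $Q$ is a factor of $F$ over $B$, both $L_Q$ and $L_{F/Q}$ are largest on $B(a,\nu)$ at the Gauss point. So, uniformly in $Q$,
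\begin{equation}\label{eq:compare}
L_Q(a,h)=L_Q(k,h)+O(\lambda^2)\qquad\text{for }h\notin(k_-,k_+).
\end{equation}
By convexity, $L_F'(a,h)=dh+O(\lambda)$ away from the ends of the range. So at weight $a$ an interval of length $O(\lambda)$ there contains $O(\lambda)$ slopes. In the same way, at weight $k$ the interval $[k_--2\lambda,k_++2\lambda]$ contains $(p-1)tk+O(\lambda)$ slopes. By Proposition \ref{prop:model}(ii), all but $O(\lambda)$ of them are equal to $k/2$.

Now let $P$ be a factor of $F$ over $B$ which is a \emph{polynomial} in $Z$, and put $f=L_P(a,\cdot)$. Compare difference quotients over $[k_--\lambda,k_-]$ and $[k_+,k_++\lambda]$ by means of \eqref{eq:compare}. We find that $L'_P(k,\cdot)$ equals $f'(k_-)+O(\lambda)$ on $[k_-,k/2)$ and $f'(k_+)+O(\lambda)$ on $[k/2,k_+]$. Integrating, and using \eqref{eq:compare} again, we get
\[
f(k_+)-f(k_-)-\tfrac12(k_+-k_-)\big(f'(k_-)+f'(k_+)\big)=O(K\lambda).
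\]
The left side equals $\Delta(k)$, where
\[
\Delta(z)=\sum_{z_-<x\leq z_+}(z/2-x)
\]
and $x$ runs through the slopes of $P$ at $a$, with multiplicity. Replacing $k$ by $K$ changes $\Delta$ by $O(K\lambda)$. So $\Delta(K)=O(p^{j/4}K^{7/4})$ for every $K$ under consideration.

Since $P$ has only finitely many slopes, we may integrate term by term. The slopes $x\geq K_+$ contribute zero, and we obtain
\[
\sum_{K_-<x<K_+}\frac{(x-K_-)(K_+-x)}{2K^2x}=\int_K^\infty\Delta(z)\,\frac{dz}{z^3}=O\big((p^j/K)^{1/4}\big).
\]
So $P$ has $O(p^{j/4}K^{3/4})$ slopes in $[2K/5,3K/5]$ at $a$. Sum this over a geometric progression of values of $K$, and use Lemma \ref{lem:crude} for the slopes of size $O(p^j)$. We conclude that
\begin{equation}\label{eq:few}
L'_P(a,4K)=O(p^{j/4}K^{3/4}),
\end{equation}
with a constant independent of $P$.

Finally, take $Q=F_\chi(\zeta Z)$. The classical forms of weight $k+2$ give
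\[
L_Q(k,2k)\geq(k-1)\dim M_{k+2}(\Gamma_0(Np),\chi),
\]
and this dimension grows linearly in $k$. By \eqref{eq:compare}, $L_Q'(a,4K)\geq c''K$ for a constant $c''>0$. Take $K=C'p^j$, with the constant $C'$ so large that $c''K$ exceeds the bound \eqref{eq:few}. Consider the finitely many irreducible factors of $Q$ over $B$ that have a slope $\leq4K$ at $a$. Their product, with multiplicities, violates \eqref{eq:few}, so one of them is not a polynomial. Its zero locus has infinite degree over $B$. An irreducible component of $\pi^{-1}(B)$ that maps onto this locus has infinite degree, and contains a point of slope at most $4K=O(1/\rho)$.
\end{proof}

\end{document}
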